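\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsthm, amssymb}

\title{Compressible Area Minimizers in Hyperbolic Surface Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{question}[definition]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^3}
\newcommand{\area}{\operatorname{area}}
\newcommand{\mass}{\operatorname{mass}}

\begin{document}
\maketitle

\begin{abstract}
We construct closed hyperbolic $3$-manifolds that fiber over the circle
and in which every surface of least area homologous to the fiber is
compressible.
\end{abstract}

\section{Introduction}

A homology class in a hyperbolic $3$-manifold can be measured by genus or
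by area. Throughout, $N$ is a closed oriented hyperbolic $3$-manifold and
$x$ is the Thurston norm [T] on $H_2(N;\R)$.

\begin{definition}
A ``minimizer'' for $\alpha \in H_2(N;\Z)$ is an integral cycle whose area
is least among all integral cycles representing $\alpha$.
\end{definition}
{\em Note:} Minimizers exist. Each is a sum $\sum m_jS_j$, where the $m_j$
are positive integers and the $S_j$ are disjoint, connected, oriented,
smoothly embedded stable minimal surfaces [F1, 5.1.6 and 5.4.15]. Its Euler
characteristic means $\sum m_j\chi(S_j)$.

\begin{question}
Suppose $N$ fibers over the circle with fiber $\Sigma$. Is there a
minimizer for $[\Sigma]$ that is isotopic to $\Sigma$?
\label{q:fiber}
\end{question}

Sullivan [Su] showed that the fibers minimize area in their homology class
for some Riemannian metric, and it is easy to write down other metrics for
which no surface isotopic to $\Sigma$ does. The hyperbolic metric ties area
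closely to topology. By an estimate of Uhlenbeck (see [H2]), a closed
orientable stable minimal surface $S$ in $N$ has
$\pi|\chi(S)| \leq \area(S) \leq 2\pi|\chi(S)|$. Bergeron,
\c{S}eng\"un and Venkatesh [BSV] and Brock and Dunfield [BD] use this to
compare least area with the Thurston norm. It shows that a minimizer $T$ for
$\alpha$ has $x(\alpha) \leq -\chi(T) \leq 2x(\alpha)$, but it does not
decide whether the first inequality is an equality. For Seifert surfaces of
hyperbolic knots that question is asked in [L, Section 8].

A fibered class is the case in which equality is most plausible. Such a
class contains just one connected incompressible surface up to isotopy. A
competitor with less area would have to be compressible, and yet gain
nothing by being compressed.

Our approach goes through classes that need not be fibered.

\begin{definition}
A class $\alpha \in H_2(N;\Z)$ is ``excessive'' if every minimizer $T$ for
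$\alpha$ has $-\chi(T) > x(\alpha)$.
\end{definition}
{\em Note:} Both sides are even integers, so then
$-\chi(T) \geq x(\alpha)+2$.

\medskip
Excessive classes are constructed in Section~\ref{sect:construct} from a
reflection group. In Section~\ref{sect:fibered} we use them to answer
Question~\ref{q:fiber} in the negative.

\begin{theorem}
There are a closed hyperbolic $3$-manifold $N$, a number $\epsilon>0$ and a
nonempty open cone $\mathcal{C} \subset H_2(N;\R)$ such that every primitive
integral class in $\mathcal{C}$ is the class of a fiber $\Sigma$, and every
minimizer $S$ for $[\Sigma]$ has the following properties.
\begin{enumerate}
\item $S$ is connected and compressible.
\item $|\chi(S)| \geq (1+\epsilon)|\chi(\Sigma)|$.
\item Every surface homotopic to $\Sigma$ has area at least
$(1+\epsilon)\area(S)$.
\end{enumerate}
Moreover, $N$ can be chosen with arbitrarily large injectivity radius.
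\label{thm:main}
\end{theorem}
{\em Note:} The examples are closed manifolds. We do not decide the
corresponding question for fibered knots in $S^3$.

\begin{corollary}
A surface that minimizes area in its homology class in a closed hyperbolic
$3$-manifold need not be incompressible. In particular, it need not be a
leaf of any taut foliation.
\end{corollary}

The passage from an arbitrary class to fibered ones relies on Agol's virtual
fibering theorem, in the following form.

\begin{theorem} (Theorem 5.1 of [A1], together with [A2])
Let $N$ be a closed oriented hyperbolic $3$-manifold and let
$\alpha \in H^1(N;\Z)$ be nonzero. There is a finite cover of $N$ in which
the pullback of $\alpha$ lies in the closure of the open cone over a fibered
face of the Thurston norm ball.
\label{thm:agol}
\end{theorem}

\section{Notation}

We identify $H_2(N)$ with $H^1(N)$, and oriented surfaces with cooriented
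ones. A real cycle is a closed $2$-current of finite mass. For
$\alpha \in H_2(N;\R)$ let $\|\alpha\|$ be the least mass of a real cycle
representing $\alpha$. This is a norm.

Let $Gr$ be the bundle of oriented tangent $2$-planes of $N$. A finite
positive measure $\theta$ on $Gr$ ``represents'' the current
$\omega \mapsto \int \omega(\xi)\,d\theta(\xi)$, whose mass is at most
$\theta(Gr)$. The fibers of $Gr$ are unit spheres in Euclidean spaces. By
strict convexity, a current $T$ of finite mass is therefore represented by
exactly one measure of total weight $\mass(T)$, which we call $\theta_T$.

We write $K$ for Gauss curvature. A minimal surface in $N$ has $K \leq -1$,
with equality everywhere only if it is totally geodesic. By Schoen's
estimate [S] and elliptic regularity, the second fundamental form of a
closed, oriented, immersed stable minimal surface in $N$ is bounded, along
with each of its derivatives, by constants independent of the surface.

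\section{Slicing}

The next lemma is known; see Federer [F2], Auer and Bangert [AB], and, for
the last assertion, Hass [H1]. We include the short proof.

\begin{lemma}
Let $\alpha$ be an integral class. Every minimizer for $\alpha$ has area
$\|\alpha\|$. If $T$ is a real cycle of mass $\|\alpha\|$ representing
$\alpha$, then $\theta_T = \int_0^1 \theta_{T_u}\,du$, where almost every
$T_u$ is a minimizer for $\alpha$. A sum of $d$ minimizers for $\alpha$ is a
minimizer for $d\alpha$. Any two components of minimizers for $\alpha$ are
disjoint, or equal as oriented surfaces.
\label{lemma:slice}
\end{lemma}

\begin{proof}
The lift of $T$ to $\Hy$ is dual to $df$, where $f$ is a function of locally
bounded variation with $f(\gamma p) = f(p)+\alpha(\gamma)$ for all
$\gamma \in \pi_1(N)$. Since $\alpha(\gamma)$ is an integer, the function
$\lfloor f-u \rfloor$ satisfies the same equation. For almost every $u$ its
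differential descends to an integral cycle $T_u$ representing $\alpha$. We
have $T=\int_0^1 T_u\,du$, and the coarea formula gives
$\mass(T)=\int_0^1 \mass(T_u)\,du$. No $T_u$ has mass below $\|\alpha\|$, so
almost every $T_u$ has mass exactly $\|\alpha\|$. This proves the first
assertion. The measure $\int_0^1\theta_{T_u}\,du$ represents $T$ and has
total weight $\mass(T)$, which proves the second.

A sum of $d$ minimizers has mass at most $d\|\alpha\|=\|d\alpha\|$. It is
thus a minimizer for $d\alpha$, and no cancellation occurs in the sum. Its
support is an embedded surface, and the last assertion follows.
\end{proof}

\section{Limits of stable surfaces}

The goal here is to show that the extra genus in an excessive class persists
in all nearby directions.

\begin{theorem}
Let $\alpha$ be excessive. Let $S_i$ be closed, oriented, immersed stable
minimal surfaces in $N$, and let $\lambda_i>0$. If
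$[S_i]/\lambda_i \rightarrow \alpha$ and
$\area(S_i)/\lambda_i \rightarrow \|\alpha\|$, then
\[
\liminf_{i \rightarrow \infty} \frac{-\chi(S_i)}{\lambda_i}
\geq x(\alpha)+2 .
\]
\label{thm:limit}
\end{theorem}

\begin{proof}
Call a component of a minimizer for $\alpha$ a leaf, and let
$\Lambda \subset Gr$ be the set of oriented tangent planes of leaves. By
Lemma~\ref{lemma:slice}, distinct leaves are disjoint. The minimizers for
$\alpha$ have bounded area and curvature, so any sequence of them has a
subsequence converging smoothly, with multiplicity, to a minimizer. Hence
$\Lambda$ is compact, and the Gauss curvature of the leaves is a continuous
function $\kappa$ on $\Lambda$.

Choose $r>0$ so small that intrinsic disks of radius $2r$ in the $S_i$ are
embedded and are graphs over their central tangent planes. Let $\mathcal{D}$
be the closure, in the smooth topology, of the set of all these oriented
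disks $(\Delta,p)$, with center $p$ marked. By Schoen's estimate,
$\mathcal{D}$ is a compact metrizable space of minimal disks.

Push the area measure of $S_i$, divided by $\lambda_i$, forward to a measure
$\nu_i$ on $\mathcal{D}$ by sending each point to the disk centered there.
Push it on to a measure $\theta_i$ on $Gr$ by taking the tangent plane at
the center. Pass to a subsequence that realizes the lower limit and along
which $\nu_i \rightarrow \nu$ and $\theta_i \rightarrow \theta$ weakly.

\bigskip

{\bf Tangent planes:}
The measure $\theta$ represents a real cycle $T$ in the class $\alpha$, and
$\theta(Gr)=\|\alpha\|$. Thus $\mass(T)=\|\alpha\|$ and $\theta=\theta_T$.
Lemma~\ref{lemma:slice} gives $\theta=\int_0^1\theta_{T_u}\,du$. In
particular, $\theta$ is supported in $\Lambda$.

\bigskip

{\bf Curvature:}
Let $(\Delta,p)$ be in the support of $\nu$. We claim that $\Delta$ agrees
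with a leaf near $p$.

Take $q \in \Delta$ within distance $r$ of $p$, and a closed neighborhood
$V$ of the plane $T_q\Delta$ in $Gr$. There are $c>0$ and an open
neighborhood $\mathcal{V}$ of $(\Delta,p)$ such that, on each disk in
$\mathcal{V}$, the points with tangent plane in $V$ have area at least $c$.
Let $c'$ be an upper bound for the areas of the disks in $\mathcal{D}$.
Consider the pairs $(p',q') \in S_i \times S_i$ at intrinsic distance less
than $2r$ for which the disk at $p'$ is in $\mathcal{V}$ and the plane at
$q'$ is in $V$. Measuring this set of pairs in the two possible orders gives
\[
c\,\nu_i(\mathcal{V}) \leq c'\,\theta_i(V).
\]
Since $\nu(\mathcal{V})>0$, it follows that $\theta(V)>0$. As $V$ was
arbitrary, $T_q\Delta$ lies in the support of $\theta$, and so in $\Lambda$.

In particular, $\Delta$ is tangent at $p$ to a leaf $L$. Two tangent minimal
surfaces that do not agree near the point of tangency meet transversally at
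points arbitrarily close to it. Suppose $\Delta$ met $L$ transversally at
such a point $q$. The plane $T_q\Delta$ is tangent to some leaf, and that
leaf would meet $L$ transversally at $q$. This is impossible, so the claim
holds.

\bigskip

The Gauss curvature at the center is a continuous function $K$ on
$\mathcal{D}$, and the claim shows that $K(\Delta,p)=\kappa(T_p\Delta)$ on
the support of $\nu$. By the Gauss--Bonnet theorem,
\[
\lim_{i \rightarrow \infty}\frac{2\pi\chi(S_i)}{\lambda_i}
= \int K\,d\nu = \int \kappa\,d\theta
= 2\pi\int_0^1\chi(T_u)\,du .
\]
Since $\alpha$ is excessive, $-\chi(T_u) \geq x(\alpha)+2$ for almost every
$u$.
\end{proof}

\section{Fibered classes}
\label{sect:fibered}

We can now prove Theorem~\ref{thm:main}, using the examples of
Section~\ref{sect:construct}. Theorem~\ref{thm:example} there supplies a
cocompact group $\Gamma$, a finite index subgroup $\Gamma^+$ and a
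homomorphism $\Gamma^+ \rightarrow \Z$. For every torsion-free finite index
subgroup $\Gamma_0 \subset \Gamma^+$ that is normal in $\Gamma$, the
homomorphism restricts to a nonzero excessive class $\alpha$ on
$N=\Hy/\Gamma_0$.

\begin{proof}
Fibered classes pull back to fibered classes, and every finite index
subgroup of $\Gamma$ contains a normal one of finite index. By
Theorem~\ref{thm:agol} we may therefore choose $\Gamma_0$ so that $\alpha$
is in the closure of the open cone $\mathcal{C}_0$ over a fibered face.
Since $\Gamma$ is residually finite, we may also make the injectivity radius
of $N$ as large as we like. Each primitive integral class
$\beta \in \mathcal{C}_0$ is the class of a connected fiber $\Sigma$, and
$x(\beta)=|\chi(\Sigma)|$ [T].

\begin{lemma}
A minimizer $S$ for $\beta=[\Sigma]$ is connected and has multiplicity one.
If $S$ is incompressible, then $\chi(S)=\chi(\Sigma)$.
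\label{lemma:connected}
\end{lemma}

\begin{proof}
A loop on a component of $S$ can be pushed off $S$, so $\beta$ vanishes on
it. Each component therefore lifts to a closed embedded surface in the
infinite cyclic cover $\Sigma \times \R$, and so represents $0$ or
$\pm\beta$. Some component represents $\beta$. Since $S$ has least area,
that component is all of $S$. It maps to $\Sigma$ with degree one, so
$\pi_1(S) \rightarrow \pi_1(\Sigma)$ is onto. If $S$ is incompressible, this
map is also injective.
\end{proof}

Thus the first conclusion of the theorem follows from the second. Let
$\mathcal{C}_i$ be the intersection of $\mathcal{C}_0$ with the cone over
the open ball of radius $1/i$ about $\alpha$. This is a nonempty open cone.
We claim that the second and third conclusions hold with
$\mathcal{C}=\mathcal{C}_i$ and $\epsilon=1/i$ for some $i$.

If not, each $\mathcal{C}_i$ contains a primitive class $\beta_i=[\Sigma_i]$
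for which one of them fails. Choose $\lambda_i>0$ with
$\beta_i/\lambda_i \rightarrow \alpha$. If the second conclusion fails, let
$S_i$ be a minimizer that violates it. Otherwise let $S_i$ be a surface of
least area homotopic to $\Sigma_i$. This exists and is an immersed stable
minimal surface [SY]. In either case $S_i$ represents $\beta_i$, and
\[
\|\beta_i\| \leq \area(S_i) \leq (1+1/i)\|\beta_i\|,
\qquad
-\chi(S_i) \leq (1+1/i)\,x(\beta_i).
\]
Both norms are continuous. Hence
$\area(S_i)/\lambda_i \rightarrow \|\alpha\|$, while
\[
\limsup_{i \rightarrow \infty} \frac{-\chi(S_i)}{\lambda_i} \leq x(\alpha).
\]
This contradicts Theorem~\ref{thm:limit}.
\end{proof}

\section{Constructing excessive classes}
\label{sect:construct}

We will build a Coxeter polyhedron that can be cut in two either by a
triangle or by a quadrilateral. The triangle has slightly smaller total
curvature, so the Thurston norm prefers it. But the triangle is totally
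geodesic and the quadrilateral cannot be, and this gives the quadrilateral
the smaller area.

Take a cube with side faces $A,X,Y,B$ in cyclic order, top face $C$ and
bottom face $C'$. Name each edge by its two faces, and assign dihedral
angles as follows.
\[
\begin{array}{l|c}
\text{edges} & \text{angle}\\ \hline
AX,\ XY,\ YB & \pi/3\\
AB,\ XC,\ YC,\ YC' & \pi/4\\
XC' & \pi/5\\
AC,\ BC,\ AC',\ BC' & \pi/n
\end{array}
\]
Truncate all eight vertices, and give every edge of the eight new triangles
the angle $\pi/2$.

For $n \geq 3$, Andreev's theorem [An1] realizes this as a compact
hyperbolic polyhedron $P_n$. Indeed, each vertex has two right angles. The
prismatic $3$-circuits are those around the triangles, and their angle sums
are less than $\pi$. No prismatic $4$-circuit enters a triangle, since any
two edges of a triangle meet, so none contains a right angle.

Let $F$ and $F'$ be the triangles at the corners $ABC$ and $ABC'$. They are
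joined by the edge $AB$, and each has area
\[
a=\frac{3\pi}{4}-\frac{2\pi}{n}.
\]

\begin{lemma}
For large $n$ there is a Lipschitz map of a quadrilateral into $P_n$, of
area less than $a$, that takes the four sides into the faces $A,X,Y,B$
respectively.
\label{lemma:quad}
\end{lemma}

\begin{proof}
Contract each edge of angle $\pi/n$ to an ideal vertex with four right
angles. The finite volume version of Andreev's theorem [An2] realizes the
result as a polyhedron $P_\infty$. Its one additional condition forbids a
face that misses an ideal vertex but is perpendicular to two opposite faces
at that vertex. There is no such face, because right angles occur only
between a triangle and the three cube faces at its corner. By hyperbolic
Dehn filling for orbifolds [DM] and Mostow rigidity, the $P_n$ can be
positioned so that their face planes converge to those of $P_\infty$.

The planes of the faces $A,X,Y,B$ of $P_\infty$ bound a region
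$R \supset P_\infty$. The faces $A$ and $Y$ share no finite or ideal point,
so their planes are ultraparallel [An3], as are those of $B$ and $X$. Thus
$R$ is combinatorially the product of a quadrilateral and a line. The
reflections in its walls generate a convex cocompact group $W$.

This group preserves no plane. To see this, let $e_A,e_B,\dots$ be the
outward unit normals of the faces of $P_\infty$ in the hyperboloid model.
The table of angles shows that $e_C-e_{C'}$ is orthogonal to $e_A$, $e_B$
and $e_Y$, but not to $e_X$. The vectors $e_A,e_B,e_Y$ are independent,
since the plane of $Y$ does not contain the edge $AB$. So $e_A,e_B,e_X,e_Y$
form a basis, and no plane is perpendicular to all four walls. No wall is
invariant either, since each meets another at angle $\pi/3$.

Let $W_0$ be a torsion-free, orientation-preserving normal subgroup of finite
index in $W$. It is a quasi-Fuchsian surface group. Surfaces of least area
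homotopy equivalent to $\Hy/W_0$ exist in its convex core [SY]. They are
embedded, and any two are disjoint or equal [FHS]. The finite group $W/W_0$
preserves each end of $\Hy/W_0$, so the highest surface in one of its orbits
is invariant, together with its coorientation. The preimage of this surface
in $\Hy$ meets $R$ in a compact minimal quadrilateral $Q$, perpendicular to
the walls, with angles $\pi/4,\pi/3,\pi/3,\pi/3$. It is not totally
geodesic, so
\[
\area(Q) < \int_Q (-K) = 2\pi-\frac{5\pi}{4}=\frac{3\pi}{4}.
\]

Let $R_n \supset P_n$ be the region bounded by the corresponding four planes
of $P_n$. These planes converge to the walls of $R$. Hence $R_n$ contains a
quadrilateral $Q_n$, with a side on each wall, such that
$\area(Q_n) \rightarrow \area(Q)$. For large $n$ we have $\area(Q_n)<a$.

Now apply nearest point projection to $P_n$. It does not increase area, and
it takes the plane of each face into that face. For suppose that $p$
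projects to a point $q$ not on $A$, say. Then $p$ is a positive multiple of
$q$ plus a nonnegative combination of the normals of the faces through $q$.
No dihedral angle is obtuse, so $\langle p,e_A\rangle<0$, and $p$ is not on
the plane of $A$.
\end{proof}

Fix such an $n$ and write $P=P_n$.

\begin{lemma}
Let $Q \subset P$ be a connected, properly embedded surface, perpendicular
to the faces and disjoint from $F$, $F'$ and the vertices. If $Q$ separates
$F$ from $F'$, then $\int_Q(-K) \geq a$. If equality holds, then
$\area(Q) \geq a$.
\label{lemma:cut}
\end{lemma}

\begin{proof}
Give an edge of $P$ with angle $\phi$ the weight $\pi-\phi$. The boundary
arcs of $Q$ are geodesics in $Q$. By the Gauss--Bonnet theorem,
$\int_Q(-K)$ is the total weight of the edge crossings of $\partial Q$,
minus $2\pi\chi(Q)$.

Since the edge $AB$ joins $F$ to $F'$, some component of $\partial Q$
crosses it an odd number of times. The edges crossed by this component then
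include $AB$ and the edges of a simple path of adjacent faces from $A$ to
$B$ that avoids $AB$, $F$ and $F'$. There are four possibilities for the
path.
\begin{enumerate}
\item It has two steps. Then it runs through $C$ or $C'$ and has weight
$2\pi-2\pi/n$.
\item It has three steps and visits a triangle. Then its other intermediate
face is $C$ or $C'$, and it has weight $2\pi-\pi/n$.
\item It has three steps and visits no triangle. Each step weighs at least
$2\pi/3$, so the weight is at least $2\pi$.
\item It has four or more steps. Each weighs at least $\pi/2$, so the weight
is at least $2\pi$.
\end{enumerate}
The edge $AB$ has weight $3\pi/4$, and $\chi(Q) \leq 1$. This gives
$\int_Q(-K) \geq a$. If equality holds, $Q$ is a disk with exactly three
sides, lying on $A,B,C$ or on $A,B,C'$. Those three faces are perpendicular
to $F$ or to $F'$. Orthogonal projection to the plane of that triangle maps
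$Q$ onto it and does not increase area.
\end{proof}

Let $\Gamma$ be the group generated by the reflections in the faces of $P$.
Let $\Gamma$ act on $\R$ so that the reflections $r_F$ and $r_{F'}$ act as
the reflections about $0$ and $1$, and all other generators act trivially.
The relations hold because $F$ and $F'$ are disjoint and meet their
neighbors at right angles. Let $s:\Gamma \rightarrow \{\pm 1\}$ record the
effect on the orientation of $\R$. Let $\Gamma^+$ consist of the elements
that preserve the orientations of both $\Hy$ and $\R$. These act on $\R$ by
integer translations, which defines a homomorphism
$\Gamma^+ \rightarrow \Z$.

\begin{theorem}
Let $\Gamma_0 \subset \Gamma^+$ be torsion-free, normal in $\Gamma$ and of
finite index. The homomorphism $\Gamma^+ \rightarrow \Z$ restricts to a
nonzero excessive class $\alpha$ on $N=\Hy/\Gamma_0$.
\label{thm:example}
\end{theorem}

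\begin{proof}
Let $G=\Gamma/\Gamma_0$ and $d=|G|$, so that $N$ is tiled by $d$ copies of
$P$. An element $g \in G$ takes $\alpha \in H^1(N)$ to $s(g)\alpha$. Choose
$k>0$ with $(r_{F'}r_F)^k \in \Gamma_0$. Then $\alpha$ takes the value $2k$
on this element, so $\alpha \neq 0$.

Choose a function $P \rightarrow [0,1]$ that is $0$ on $F$, is $1$ on $F'$,
and has a triangle parallel to $F$ as its level set at $1/2$. Its
equivariant extension descends to a map $N \rightarrow \R/\Z$ inducing
$\alpha$. Hence the $d$ copies of this triangle form a surface representing
$\alpha$. The quadrilateral of Lemma~\ref{lemma:quad} is homologous to the
triangle, relative to the faces other than $F$ and $F'$. So its $d$ copies
also form a cycle representing $\alpha$. Therefore
\begin{equation}
2\pi x(\alpha) \leq da
\qquad\text{and}\qquad
\|\alpha\| < da .
\label{eq:bounds}
\end{equation}

Let $T$ be a minimizer for $\alpha$, regarded as a cooriented surface. By
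Lemma~\ref{lemma:slice},
\[
U=\sum_{g \in G} s(g)\,gT
\]
is a minimizer for $d\alpha$, with $\chi(U)=d\chi(T)$ and
$\area(U)=d\area(T)$. Its support is an embedded $G$-invariant surface, and
$g$ multiplies its coorientation by $s(g)$.

The reflections in $F$ and $F'$ reverse the coorientation. So a component of
$U$ that meets one of their mirrors is tangent to it, and by invariance lies
in it. The reflections in the other faces preserve the coorientation, so $U$
is perpendicular to those faces. Also $U$ misses the vertices outside
$F \cup F'$, because their stabilizers fix no nonzero tangent vector. Thus
$U \cap P$ consists of $F$ and $F'$, with multiplicities $m,m' \geq 0$, and
of disjoint connected surfaces $Q_j$, with multiplicities $m_j$, positioned
as in Lemma~\ref{lemma:cut}. Each copy of $F$ or $F'$ belongs to two tiles,
so
\begin{align}
-2\pi\chi(T) &= \frac{m+m'}{2}\,a+\sum_j m_j\int_{Q_j}(-K),
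\label{eq:chi}\\
\area(T) &= \frac{m+m'}{2}\,a+\sum_j m_j\area(Q_j).
\label{eq:area}
\end{align}
All the terms are nonnegative.

Let $J$ be the set of those $j$ for which $Q_j$ separates $F$ from $F'$.
Since $P$ is a ball, each $Q_j$ separates it. Hence there is an arc from the
interior of $F$ to the interior of $F'$ that crosses each $Q_j$ with
$j \in J$ once and misses the others. Reflecting this arc repeatedly at its
ends produces a loop in $N$, made of $2k$ copies of the arc, on which
$d\alpha$ takes the value $\pm 2kd$. Counting the intersections of this loop
with $U$ gives
\begin{equation}
\frac{m+m'}{2}+\sum_{j \in J} m_j \geq d .
\label{eq:count}
\end{equation}

Suppose that $-\chi(T) \leq x(\alpha)$. Then $-2\pi\chi(T) \leq da$ by
(\ref{eq:bounds}). By (\ref{eq:chi}), (\ref{eq:count}) and
Lemma~\ref{lemma:cut}, we must have $\int_{Q_j}(-K)=a$ for every $j \in J$.
The same lemma then gives $\area(Q_j) \geq a$ for these $j$. Now
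(\ref{eq:area}) and (\ref{eq:count}) show that $\area(T) \geq da$, contrary
to (\ref{eq:bounds}). Hence $-\chi(T)>x(\alpha)$, and $\alpha$ is excessive.
\end{proof}

\section{References}

\setlength{\parindent}{0pt}
\setlength{\parskip}{.15in}

[A1] Agol, Ian, {\it Criteria for virtual fibering}. J. Topol. 1 (2008),
269--284.

[A2] Agol, Ian, {\it The virtual Haken conjecture}, with an appendix by
Agol, Groves and Manning. Doc. Math. 18 (2013), 1045--1087.

[An1] Andreev, E. M., {\it Convex polyhedra in Lobachevskii spaces}.
Mat. Sb. 81 (1970), 445--478.

[An2] Andreev, E. M., {\it Convex polyhedra of finite volume in Lobachevskii
space}. Mat. Sb. 83 (1970), 256--260.

[An3] Andreev, E. M., {\it The intersection of the planes of the faces of
polyhedra with acute angles}. Mat. Zametki 8 (1970), 521--527.

[AB] Auer, Franz; Bangert, Victor, {\it Minimising currents and the stable
norm in codimension one}. C. R. Acad. Sci. Paris S\'er. I 333 (2001),
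1095--1100.

[BSV] Bergeron, Nicolas; \c{S}eng\"un, Mehmet Haluk; Venkatesh, Akshay,
{\it Torsion homology growth and cycle complexity of arithmetic manifolds}.
Duke Math. J. 165 (2016), 1629--1693.

[BD] Brock, Jeffrey; Dunfield, Nathan, {\it Norms on the cohomology of
hyperbolic 3-manifolds}. Invent. Math. 210 (2017), 531--558.

[DM] Dunbar, William; Meyerhoff, Robert, {\it Volumes of hyperbolic
3-orbifolds}. Indiana Univ. Math. J. 43 (1994), 611--637.

[F1] Federer, Herbert, {\it Geometric measure theory}. Springer, New York,
1969.

[F2] Federer, Herbert, {\it Real flat chains, cochains and variational
problems}. Indiana Univ. Math. J. 24 (1974), 351--407.

[FHS] Freedman, Michael; Hass, Joel; Scott, Peter, {\it Least area
incompressible surfaces in 3-manifolds}. Invent. Math. 71 (1983), 609--642.

[H1] Hass, Joel, {\it Surfaces minimizing area in their homology class and
group actions on 3-manifolds}. Math. Z. 199 (1988), 501--509.

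[H2] Hass, Joel, {\it Acylindrical surfaces in 3-manifolds}. Michigan Math.
J. 42 (1995), 357--365.

[L] {\it Globally least-area Seifert surfaces for hyperbolic links}.
Preprint (2026), arXiv:2612.09825.

[S] Schoen, Richard, {\it Estimates for stable minimal surfaces in three
dimensional manifolds}. Seminar on minimal submanifolds, 111--126, Ann. of
Math. Stud. 103, Princeton Univ. Press, 1983.

[SY] Schoen, Richard; Yau, Shing-Tung, {\it Existence of incompressible
minimal surfaces and the topology of three dimensional manifolds with
non-negative scalar curvature}. Ann. of Math. 110 (1979), 127--142.

[Su] Sullivan, Dennis, {\it A homological characterization of foliations
consisting of minimal surfaces}. Comment. Math. Helv. 54 (1979), 218--223.

[T] Thurston, William, {\it A norm for the homology of 3-manifolds}. Mem.
Amer. Math. Soc. 59 (1986), no. 339, 99--130.

\end{document}
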